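\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fp{\mathfrak{p}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\inpr[2]{\langle{#1,#2}\rangle}

\title{The number of $3^n$ subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

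\begin{document}

\begin{abstract}
Izumi described the $3^n$ subfactors by the solutions of a system of polynomial equations.
We estimate the number of these subfactors from both sides.
For every $n$, we attach a $3^n$ subfactor to each conjugacy class of trace $n$ and determinant $-1$ in $GL_2(\Z)$,
and prove that the subfactor determines the class.
Hence there are at least $n^{1-o(1)}$ subfactors with principal graph $3^n$,
and there is more than one unless $n=1,2,3,5,7,13,17$.
This part rests on the work of Radchenko and Wheeler on Stark units.
For odd $n$, we prove that there are at most $\exp(Cn^{4/7}\log n)$ of them.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
A finite depth subfactor of the hyperfinite II$_1$ factor is determined by its standard invariant,
and by Ocneanu rigidity only finitely many standard invariants share a principal graph (see \cite{ENO05}).
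The classification problem for a given graph therefore has a numerical form, namely to find this finite number.
For the Dynkin diagrams $A$, $D$, $E$ the number is at most two.
We study it for the first family of graphs that appears beyond index 4, where it turns out to be unbounded.

The graph $3^n$ is the star with $n$ legs of length three.
The subfactor discovered by Haagerup, and constructed in \cite{AH99}, has principal graph $3^3$.
The ends of the legs of a $3^n$ subfactor form a group $G$ of order $n$, and one also speaks of a $3^G$ subfactor.
Its index is $d+1$, where
$$d=\frac{n+\sqrt{n^2+4}}{2}.$$
Extending \cite{I01}, Izumi \cite{I18} proved that the $3^G$ subfactors correspond bijectively to the solutions of
explicit polynomial equations modulo an explicit equivalence, provided that $G$ is abelian and is inverted by the
generating object. The proviso always holds for odd $n$.
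The theorem does not tell how many solutions there are.
Solutions for small groups were found in \cite{I01}, \cite{EG11}, \cite{I18}.

Infinitely many solutions became available only recently.
Huang \cite{H26} and Gannon--Schopieray--Yadav \cite{GSY26} solved the non-unitary version of the equations
for each odd cyclic group by means of the double sine function.
The latter paper also enumerates the solutions for odd $n\leq 43$ by reduction modulo 2.
Radchenko--Wheeler \cite{RW26} attached a finite quantum dilogarithm, and hence a near-group category,
to each hyperbolic element of $SL_2(\Z)$ with positive trace.
They then proved the rank one abelian Stark conjecture for real quadratic fields \cite{RWS},
which shows that suitable Galois conjugates of these functions are unitary (see \cite[Section 1.2]{GRW26}).
In the opposite direction, \cite{GSY26} and Chapdelaine \cite{C26} give effective finiteness results for
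equations of this type, but we know of no earlier upper bound that is better than exponential.

Let $\cN(n)$ be the number of $3^n$ subfactors, counted up to isomorphism of standard invariants.
Let $H(n)$ be the number of conjugacy classes in $GL_2(\Z)$ with trace $n$ and determinant $-1$,
which is the sum of the class numbers of the quadratic orders containing $\Z[d]$.
Our first result is an injection from these conjugacy classes into the $3^n$ subfactors (Theorem \ref{lower}).
It gives
$$\cN(n)\geq H(n)\geq n^{1-o(1)}\qquad\text{for all } n.$$
Our second result (Theorem \ref{upper}) is the subexponential bound
$$\cN(n)\leq \exp(Cn^{4/7}\log n)\qquad\text{for odd } n.$$
We expect that $\cN(n)=H(n)$, but we have not been able to prove this.

This paper is arranged in the following way.
Section 2 states the results that we quote.
In Section 3, we turn a finite quantum dilogarithm into a solution of Izumi's equations.
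The construction is modeled on the de-equivariantization of near-group categories in \cite[Section 12]{I17},
but we check the equations directly, and treat even and odd $n$ together.
In Section 4, we recover the conjugacy class from the subfactor.
As in Stark's argument that his units generate class fields, the point is the non-vanishing of $L'(0,\chi)$.
Section 5 contains the upper bound, and uses no number theory.
There we prove a form of Ocneanu rigidity that is uniform in $n$, and combine it with a method that
Kerenidis--de Wolf \cite{KW04} introduced for locally decodable codes (see also \cite{BG20}).
Small values of $n$ are discussed in Section 6.

\section{Preliminaries}
We fix $n\geq 1$, and we often use $d^2=nd+1$ without comment.

\subsection{The polynomial equations}
Let $G$ be an abelian group of order $n$.
The unknowns in \cite[Eq.(4.1)--(4.9), (6.1)]{I18} are signs $\epsilon_h(g)$, cube roots of unity $\eta_g$,
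and complex numbers $A_g(h,k)$, where $g,h,k\in G$.
Every solution that we meet has $\eta_g=1$, and in that case the system is
\begin{gather}
\epsilon_{h+k}(g)=\epsilon_h(g)\epsilon_k(g+2h),\qquad \epsilon_h(0)=1,\label{P1}\\
\sum_{h}A_g(h,0)=-\frac1d,\qquad A_0(h,0)=\delta_{h,0}-\frac{1}{d-1},\label{P2}\\
\sum_{h}A_g(h-g,k)\overline{A_{g'}(h-g',k)}=\delta_{g,g'}-\frac{\delta_{k,0}}{d},\label{P3}\\
A_{g+2h}(p,q)=\epsilon_h(g)\epsilon_h(g+p)\epsilon_h(g+q)\epsilon_h(g+p+q)A_g(p,q),\label{P4}\\
A_g(h,k)=\overline{A_g(k,h)}=\epsilon_h(g)\epsilon_h(g+k)A_{g+h}(h,k),\label{P5}\\
A_g(h,k)=\epsilon_{-k}(g+h)\epsilon_{-k}(g+k)\epsilon_{-k}(g+h+k)A_g(-k,h-k),\label{P6}
\end{gather}
\begin{align}\label{P7}
&\sum_{t}A_g(x+y,t)A_{g-p+x}(-x,t+p)A_{g-q+x+y}(-y,t+q)+\frac{\delta_{x,0}\delta_{y,0}}{d}\\
&\quad=A_g(p+x,q+x+y)A_{g-p}(q+y,p+x+y)\,\epsilon_p(g-p+x)\nonumber\\
&\qquad\times\epsilon_{p+x}(g-p+q+y)\epsilon_q(g-q+x+y)\epsilon_{q+y}(g-q+x).\nonumber
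\end{align}
Equivalence of solutions is generated by group isomorphisms, gauge transformations, and an action of $H^2(G,\T)$.
By \cite[Section 3 and Theorem 5.6]{I18}, the last two multiply $A_g(h,k)$ by a factor
\begin{equation}\label{equiv}
\mu(g)\mu(g+h)\mu(g+k)\mu(g+h+k)\overline{\omega(g+k,h)\omega(h,g)},
\end{equation}
where $\mu:G\to\{\pm1\}$, and $\omega$ is a 2-cocycle with $\omega(g,h)\omega(h,g)=1$.

\begin{theorem}[{\cite[Theorems 7.2 and 7.3]{I18}}]\label{Izumi}
The equivalence classes of solutions are in bijection with those $3^G$ subfactors for which $G$ is abelian and
the fusion rule $[\alpha_g][\rho]=[\rho][\alpha_{-g}]$ holds.
If $n$ is odd, every $3^n$ subfactor is of this kind.
\end{theorem}

We will distinguish solutions by the function
$$\Delta(k)=\det\big(A_g(h-g,k)\big)_{g,h\in G},\qquad k\in G.$$

\begin{lemma}\label{invariant}
Equivalent solutions have the same function $\Delta$, up to an isomorphism of their groups.
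\end{lemma}

\begin{proof}
The cocycle identity gives $\omega(g+k,h-g)\omega(h-g,g)=\omega(k,h)/\omega(k,g)$.
Hence the factor (\ref{equiv}) conjugates our matrix by a diagonal matrix.
\end{proof}

\subsection{Lattices}
Let $K=\Q(d)\subset\R$, with conjugation $\xi\mapsto\xi'$ and maximal order $\cO_K$.
We have $d'=-1/d$. The element $\varpi=d+1$ has norm $n$ and trace $n+2$.
By a \emph{lattice} we mean a subgroup $\Lambda\cong\Z^2$ of $K$ with $d\Lambda=\Lambda$.
The lattices $\Lambda$ and $\xi\Lambda$, $\xi\in K^\times$, are said to be homothetic.
Taking the matrix of multiplication by $d$ identifies the homothety classes with the conjugacy classes counted by $H(n)$.
A lattice is a locally principal module over its order $\cO(\Lambda)=\{\xi\in K;\;\xi\Lambda\subset\Lambda\}$, and so
$$H(n)=\sum_{\Z[d]\subset\cO\subset\cO_K}|\Pic(\cO)|.$$
We call $[\cO_K:\cO(\Lambda)]$ the conductor of $\Lambda$, and set $G_\Lambda=\Lambda/\varpi\Lambda$, a group of order $n$.

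\begin{lemma}\label{conductor} Let $f$ be the conductor of $\Lambda$.
\begin{itemize}
\item[(1)] The odd prime factors of $f$ are at least $5$ and do not divide $n$.
If $f$ is even, then $4\nmid f$, $4\mid n$, and $2$ is unramified in $K$.
\item[(2)] If $4\mid n$ and $f$ is odd, then $G_\Lambda\cong\Z_2\times\Z_{n/2}$. Otherwise $G_\Lambda$ is cyclic.
\end{itemize}
In particular, the group $G_\Lambda$ determines the parity of $f$.
\end{lemma}

\begin{proof}
The number $f^2$ divides $n^2+4$, which is prime to 3.
If $n\equiv2\pmod 4$, then $(n^2+4)/4$ is not a discriminant.
If $4\mid n$, the order $\Z[\varpi/2]$ has odd discriminant and contains $\Z[d]$ with index 2.
This proves (1).
The smaller invariant factor of $G_\Lambda$ is the largest integer $j$ with $\varpi/j\in\cO(\Lambda)$.
Since $j\mid n+2$ and $j^2\mid n$, we have $j\leq 2$, and (2) follows.
\end{proof}

\subsection{Finite quantum dilogarithms}
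In each homothety class we fix a lattice $\Lambda=\Z\tau+\Z$ with $0<\tau'<1<\tau$.
For $x=x_1\tau+x_2$ and $y=y_1\tau+y_2$ in $\Lambda$, we write $x\wedge y=x_1y_2-x_2y_1$.
With $\zeta=e^{\pi i/n}$, we put
\begin{equation}\label{metric}
a(x)=(-1)^{x_1+x_2+x_1x_2}\zeta^{(dx)\wedge x},\qquad \inpr{x}{y}=\zeta^{2(dx)\wedge y}.
\end{equation}
These descend to a quadratic form on $\Gamma=\Lambda/n\Lambda$ and a non-degenerate symmetric bicharacter,
with $a(x+y)=a(x)a(y)\inpr{x}{y}$.

Multiplication by $d^2=1+nd$ on $\Lambda$ is a matrix in $SL_2(\Z)$ of trace $n^2+2$.
Let $F^\pm:\Gamma\to\C^\times$ be the functions attached to this matrix in \cite{RW26}.
They agree away from $0$, where we denote them by $F$, and $F^\pm(0)=d^{\pm1}$.

\begin{theorem}[{\cite[Theorems 1 and 2]{RW26}}]\label{RW}
The values of $F^\pm$ are algebraic, and there is a root of unity $\mu_0$ such that
\begin{gather}
F^+(u)F^-(-u)=a(u)^{-1},\qquad \frac1n\sum_{x\in\Gamma}\inpr{x}{u}F^+(x)=\frac{\mu_0}{F^-(u)},\label{F1}\\
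\frac1n\sum_{x\in\Gamma}\inpr{x}{u}\frac{F^+(x)}{F^-(x+v)}=\frac{F^+(u+v)}{F^-(u)F^-(v)},\qquad (u,v)\neq(0,0).\label{F2}
\end{gather}
\end{theorem}

For a coset $X$ of a lattice satisfying $d^2X=X$, we define
$$Z(s,X)=\sum_{\xi\in (X\setminus\{0\})/d^{2\Z}}\sgn(\xi')|\xi\xi'|^{-s}$$
and continue it analytically. For $u\neq0$ in $\Gamma$, we have
\begin{equation}\label{Shintani}
F(u)^2=a(u)^{-1}|F(u)|^2,\qquad \log|F(u)|=-\frac12Z'(0,u+n\Lambda).
\end{equation}
The first formula is recorded in \cite[Section 4]{GRW26}.
The second is Shintani's limit formula; see \cite[Section 2.3]{RW26} for maximal orders and
\cite[Theorem 1.1]{K24} for arbitrary orders.

We say that a Hecke character $\chi$ of $K$ has \emph{type $(+,-)$} if it has finite order and
its archimedean part is $\xi\mapsto\sgn(\xi')$.
Then $L(s,\chi)$ has a simple zero at $s=0$, and the cyclic extension $K_\chi$ of $K$ cut out by $\chi$ lies in $\R$.
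Part (1) below is the rational form of the rank one abelian Stark conjecture (see \cite[Chapter IV]{T84}).
Part (2) is a consequence of it, stated in \cite[Section 1.2]{GRW26}.

\begin{theorem}[Radchenko--Wheeler \cite{RWS}]\label{Stark}
\begin{itemize}
\item[(1)] For $\chi$ of type $(+,-)$, there is $\beta\in K_\chi^\times\otimes\Q$ such that every faithful character
$\chi_1$ of $\Gal(K_\chi/K)$ satisfies
$$L'(0,\chi_1)=\sum_{\theta\in\Gal(K_\chi/K)}\chi_1(\theta)\log|\theta\beta|.$$
\item[(2)] If $\sigma\in\Gal(\overline{\Q}/\Q)$ and $\sigma(d)=d'$, then $|\sigma F(u)|=1$ for $u\neq0$.
\end{itemize}
\end{theorem}

We fix one such $\sigma$, the same for all lattices.

\section{Solutions associated with lattices}
In this section, we write $G=G_\Lambda$ and $L=\varpi\Lambda/n\Lambda$, so that $G=\Gamma/L$ and $|L|=n$.

\begin{lemma}\label{Lagrangian}
We have $a=1$ on $L$, $L=L^\perp$, and $F=1$ on $L\setminus\{0\}$.
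\end{lemma}

\begin{proof}
The function $\kappa(x)=x_1+x_2+x_1x_2$ modulo 2 is the indicator of $\Lambda\setminus2\Lambda$, and so $\kappa(dx)\equiv\kappa(x)$.
For $l=dw+w$, we get $\kappa(l)\equiv(dw)\wedge w$, while $(dl)\wedge l=n\,(dw)\wedge w$.
Thus $a(l)=1$, and $L=L^\perp$ by counting.

Let $v\in L\setminus\{0\}$.
Since $(d-1)\varpi=nd$, multiplication by $d$ preserves the coset $v+n\Lambda$.
It reverses the sign of $\xi'$, and so $Z(s,v+n\Lambda)=0$.
By Eq.(\ref{Shintani}) and (\ref{F1}), we get $F(v)=F(-v)=\pm1$.
Summing Eq.(\ref{F2}) over $u\in L$ now gives
$$R+2dF(v)=F(v)\big(R+2dF(v)\big),\qquad R=\sum_{x\in L\setminus\{0,-v\}}F(x)F(x+v).$$
As $R$ is an integer and $d$ is irrational, we conclude $F(v)=1$.
\end{proof}

We put $E=\sigma\circ F^+$, and from now on we replace $\zeta$ in Eq.(\ref{metric}) by $\sigma(\zeta)$.
Then $E(0)=-1/d$, and Theorem \ref{Stark} gives $|E(x)|^2=1-\frac nd\delta_{x,0}$ and $1/\sigma F^-(x)=\overline{E(x)}$ for all $x$.
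Hence
\begin{gather}
\overline{E(u)}=a(u)E(-u)=\frac1n\sum_{x\in\Gamma}\inpr{x}{u}E(x),\label{E1}\\
\frac1n\sum_{x\in\Gamma}\inpr{x}{u}E(x)\overline{E(x+v)}=E(u+v)\overline{E(u)E(v)}+\frac{n^2}{d}\delta_{u,0}\delta_{v,0}.\label{E2}
\end{gather}
The constant $\sigma(\mu_0)$ has disappeared because summation over $u\in L$ shows that it fixes the
non-zero real number $\sum_{l\in L}E(l)=n-1-1/d$.
The case $u=v=0$ of Eq.(\ref{E2}) reads $n-d^{-1}=-d^{-3}+n^2d^{-1}$, which follows from $1-d^{-2}=n/d$.

We introduce a bicharacter of $\Lambda$ by
$$\psi(x,y)=(-1)^{x_1y_1+x_2y_2+x_1y_2}\zeta^{((d-1)x)\wedge y}.$$
It satisfies $\psi(x,x)=a(x)$, and hence $\psi(x,y)\psi(y,x)=\inpr{x}{y}$.
For $l\in\varpi\Lambda$, we have $(d-1)l\in n\Lambda$, and so $\psi(l,y)=\pm1$.
For $h,k\in\Lambda$, we define
$$B(h,k)=\frac1n\sum_{l\in L}E(k+l)\inpr{l}{h},\qquad A(h,k)=\psi(h,k)B(h,k).$$
Then for $l\in\varpi\Lambda$,
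\begin{equation}\label{quasi}
A(h+l,k)=\psi(l,k)A(h,k),\qquad A(h,k+l)=\psi(l,h)A(h,k).
\end{equation}
In the next lemma, sums run over representatives of $G$, on whose choice they do not depend by Eq.(\ref{quasi}).
Kronecker symbols are taken in $G$, and whenever one of them is non-zero,
we assume that the corresponding elements of $\Lambda$ are equal.

\begin{lemma}\label{cover} We have
\begin{gather}
A(h,0)=\delta_{h,0}-\frac1{d-1},\qquad A(h,k)=\overline{A(k,h)}=A(-k,h-k),\label{A1}\\
\sum_hA(h-g,k)\overline{A(h-g',k)}=\delta_{g,g'}-\frac{\delta_{k,0}}{d},\label{A2}
\end{gather}
\begin{align}\label{A3}
&\sum_tA(x+y,t)A(-x,t+p)A(-y,t+q)\\
&\qquad=A(p+x,q+x+y)A(q+y,p+x+y)-\frac{\delta_{x,0}\delta_{y,0}}{d}.\nonumber
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{Lagrangian} gives $A(h,0)=\delta_{h,0}-(1+1/d)/n$, and $(1+1/d)/n=1/(d-1)$.
Inserting the two expressions in Eq.(\ref{E1}) into $\overline{B(h,k)}$, and using $L=L^\perp$, we get
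$$\overline{B(h,k)}=a(k)B(h-k,-k)=\inpr{h}{k}B(k,h).$$
Thus $\overline{A(h,k)}=A(h-k,-k)=A(k,h)$, which proves Eq.(\ref{A1}).
By orthogonality of characters, the left-hand side of Eq.(\ref{A2}) is
$$\psi(g'-g,k)\,\frac1n\sum_{l\in L}|E(k+l)|^2\inpr{l}{g'-g},$$
and this equals the right-hand side.

In Eq.(\ref{E2}), we replace $(u,v)$ by $(u+l,v+m)$, multiply by $\overline{\inpr{l}{p}\inpr{m}{q}}$,
and average over $l,m\in L$. The left-hand side becomes
$$\frac1n\sum_{x\in p+L}\inpr{x}{u}E(x)\overline{B(q,x+v)}=\inpr{p}{u}B(u+q,p)\overline{B(q,p+v)}.$$
Since $E(k+l)=\sum_tB(t,k)\overline{\inpr{l}{t}}$, the right-hand side becomes
$$\sum_tB(t,u+v)\overline{B(t+p,u)B(t+q,v)}+\frac{\delta_{u,0}\delta_{v,0}}{d}.$$
After multiplication by $\overline{\psi(p,u)\psi(q,v)}$, the resulting identity is
$$\sum_tA(t,u+v)A(u,t+p)A(v,t+q)=A(u+q,p)A(p+v,q)-\frac{\delta_{u,0}\delta_{v,0}}{d}.$$
We set $u=-x$, $v=-y$, and use $A(t,-x-y)=A(x+y,t+x+y)$.
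Replacing $(t,p,q)$ by $(t-x-y,\,p+x+y,\,q+x+y)$, we obtain Eq.(\ref{A3}).
\end{proof}

The function $A$ descends to $G$ only up to signs, and these signs will produce the cocycle $\epsilon$.

\begin{lemma}\label{signs}
There is a map $\Lambda\to\{\pm1\}$, $g\mapsto[g]$, which is $1$ on $2\Lambda$ and satisfies
$[g+l]=[g][l]\psi(l,g)$ for all $g\in\Lambda$ and $l\in\varpi\Lambda$.
\end{lemma}

\begin{proof}
On $\varpi\Lambda$, the form $\psi$ is $\{\pm1\}$-valued and alternating, as $\psi(l,l)=a(l)=1$.
Moreover $\psi(l,2h)=1$ for $h\in\Lambda$.
So $\psi$ induces an alternating form on the $\mathbb{F}_2$-space $(\varpi\Lambda+2\Lambda)/2\Lambda$,
and a quadratic refinement of this form defines $[g]$ on $\varpi\Lambda+2\Lambda$.
In each remaining coset of $\varpi\Lambda$, we choose $g_0$ and put $[g_0+l]=[l]\psi(l,g_0)$.
\end{proof}

\begin{theorem}\label{construction} The functions
$$\epsilon_h(g)=[g][g+2h],\qquad A_g(h,k)=[g][g+h][g+k][g+h+k]A(h,k)$$
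descend to $G_\Lambda$ and solve Eq.(\ref{P1})--(\ref{P7}).
For this solution,
$$\Delta(k)=\prod_{l\in L}E(k+l).$$
\end{theorem}

\begin{proof}
They descend by Eq.(\ref{quasi}) and Lemma \ref{signs}.
We may therefore check the equations on any lifts, and we choose lifts as in Lemma \ref{cover}.
Eq.(\ref{P1}) and (\ref{P4}) are immediate.
In Eq.(\ref{P2}), (\ref{P5}), and (\ref{P6}), the brackets cancel in pairs, and Eq.(\ref{A1}) applies.
The left-hand side of Eq.(\ref{P3}) is that of Eq.(\ref{A2}) times $[g][g+k][g'][g'+k]$,
and this sign is 1 if $g=g'$ or $k=0$.
In Eq.(\ref{P7}), the brackets in each term of the sum, as well as those on the right-hand side, multiply to
$$[g][g+x+y][g-p][g-p+x][g-q+x][g-q+x+y].$$
This sign is 1 if $x=y=0$, and so Eq.(\ref{P7}) follows from Eq.(\ref{A3}).

The matrix $(A_g(h-g,k))_{g,h}$ is conjugate, by a diagonal matrix, to the convolution matrix $(B(h-g,k))_{g,h}$.
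The eigenvalues of the latter are $E(k+l)$, $l\in L$.
\end{proof}

We denote by $\mathcal{S}_\Lambda$ the $3^{G_\Lambda}$ subfactor that Theorem \ref{Izumi} attaches to this solution.

\section{Recovering the lattice from the subfactor}
Let $\mathbb{A}_f$ be the ring of finite adeles of $K$, and let $\hat X$ be the closure of $X\subset K$ in it.
We write $X_p$ for the closure in $K_p=K\otimes\Q_p$, and give $\cO_{K,p}^\times$ measure 1.
For $\chi$ of type $(+,-)$ and a coset $X$ of a lattice, we have
$$\int_{\mathbb{A}_f^\times\cap\hat X}\chi(t)|t|^s\,d^\times t=L(s,\chi)\prod_pP_p(s,\chi,X_p).$$
Here $P_p$ is the local integral divided by the Euler factor at $p$.
It is a Laurent polynomial in $p^{-s}$, and it equals 1 for almost all $p$.
We denote the value of the product at $s=0$ by $P(\chi,X)$.
It is equivariant for the action of $\Aut(\C)$ on $\chi$.
If $\hat Y=t\hat X$ with $t\in\mathbb{A}_f^\times$, then $P(\chi,Y)=\chi(t)P(\chi,X)$.

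\begin{lemma}\label{independence}
If $Z'(0,X)=Z'(0,Y)$, then $P(\chi,X)=P(\chi,Y)$ for every $\chi$ of type $(+,-)$.
\end{lemma}

\begin{proof}
We choose an open subgroup $U\subset\hat\cO_K^\times$ that preserves $\hat X$ and $\hat Y$ and
lies in the kernel of the given character.
Let $\cX$ be the set of characters of type $(+,-)$ trivial on $U$.
It is a coset of the dual of the finite group $\mathbb{A}_f^\times/K^\times U$.
So $\sum_{\chi\in\cX}\chi(t)$ vanishes outside $K^\times U$, and equals $|\cX|\sgn(\xi')$ on $\xi U$.
Consequently, the sum over $\cX$ of the above integrals is $Z(s,X)$ times a positive constant depending only on $U$.
With $c(\chi)=P(\chi,X)-P(\chi,Y)$, the hypothesis becomes
$$\sum_{\chi\in\cX}c(\chi)L'(0,\chi)=0.$$

Let $\tilde K\subset\R$ be the compositum of the fields $K_\chi$, $\chi\in\cX$.
We apply Theorem \ref{Stark} (1) to each $\Aut(\C)$-orbit in $\cX$.
The sum of $c(\chi)\chi(\theta)$ over an orbit is rational, and so we obtain $\beta\in\tilde K^\times\otimes\Q$ with
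$$\log|\theta\beta|=\sum_{\chi\in\cX}\overline{\chi(\theta)}c(\chi)L'(0,\chi),\qquad\theta\in\Gal(\tilde K/K).$$
Since $\tilde K$ is real, $\log|\beta|=0$ forces $\beta$ to be trivial.
Thus all these sums vanish, and $c(\chi)L'(0,\chi)=0$ for each $\chi$.
Finally, $L'(0,\chi)\neq0$.
\end{proof}

Next we examine the primes where an order is not maximal.

\begin{lemma}\label{local}
Let $\cO$ be the order of a lattice. If $\chi$ is trivial on $\cO_p^\times$, then $P_p(0,\chi,\cO_p)\neq0$.
\end{lemma}

\begin{proof}
Put $R_j=\Z_p+p^j\cO_{K,p}$, and write $\cO_p=R_m$. We may assume $m\geq1$.
Let $\kappa=1,0,-1$ according as $p$ is split, ramified, or inert.
For $j\geq1$, we have $R_j=R_j^\times\sqcup pR_{j-1}$, and $R_j^\times$ has measure $p^{1-j}/(p-\kappa)$.
With $z=\overline{\chi(p)}$ and $e=L_p(0,\chi)^{-1}$, this gives
$$z^mP_p(0,\chi,R_m)=P_p(0,\chi,R_0)+\frac{ep}{p-\kappa}\sum_j\Big(\frac zp\Big)^j,$$
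where $j$ runs over those $1\leq j\leq m$ for which $\chi$ is trivial on $R_j^\times$.

Suppose that $\chi$ is ramified above $p$.
Being trivial on $\Z_p^\times$, it is ramified at every prime above $p$.
So $e=1$, the first term is 0, and the geometric sum is non-zero.

Otherwise the first term is 1.
If $p$ is not split, then $|e|\leq2$, and by Lemma \ref{conductor} either $p\geq5$ or $(p,m,\kappa)=(2,1,-1)$.
In both cases the second term has modulus less than 1.
If $p$ is split, then $z=z_1z_2$ and $ez=(1-z_1)(1-z_2)$ with $z_1,z_2\in\T$.
Multiplied by $(p-1)(1-z/p)$, our expression becomes
$$\frac{(p-z_1)(p-z_2)}{p}-(1-z_1)(1-z_2)\Big(\frac zp\Big)^m.$$
This is non-zero because $|p-z_i|^2-p|1-z_i|^2=(p-1)^2>0$.
\end{proof}

Let $\fn$ be an ideal of $\cO_K$ with $\cO_K/\fn\cong\Z_c$.
For a lattice $M$ of conductor prime to $c$, let $M[\fn]$ be the subgroup of $K/M$ annihilated by $\fn\cap\cO(M)$.
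It is cyclic of order $c$.

\begin{prop}\label{homothety}
Assume that the group of units of $\cO_K$ congruent to $1$ modulo $\fn$ is generated by $-d$.
Let $M_1,M_2$ be lattices whose conductors are prime to $c$ and have the same parity.
If a group isomorphism $\phi:M_1[\fn]\to M_2[\fn]$ satisfies
$$Z'(0,x+M_1)=Z'(0,\phi(x)+M_2),\qquad x\in M_1[\fn],$$
then $M_1$ and $M_2$ are homothetic.
\end{prop}

\begin{proof}
We put $\cO=\cO(M_1)$ and
$$W=\prod_{p\nmid c}\cO_{K,p}^\times,\qquad W_1=\prod_{p\nmid c}\cO_p^\times,\qquad
V=\prod_{p\mid c}\big(\cO_{K,p}^\times\cap(1+\fn\cO_{K,p})\big).$$
Let $\cX$ be the set of characters of type $(+,-)$ trivial on $W_1V$.
We claim that every character $\chi_0$ of $W/W_1$ extends to a member of $\cX$.
Indeed, consider the character of the open subgroup $(\R^\times)^2WV$ of the ideles that is
$\sgn(\xi')$ at infinity, $\chi_0$ on $W$, and trivial on $V$.
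The principal ideles in this subgroup are the powers of $-d$.
The character is trivial on them, since $(-d)'>0$ and $-d\in\cO^\times$.
Hence it extends to a Hecke character of finite order.

Given $\chi\in\cX$, we choose $x\in M_1[\fn]$ whose annihilator is the part of the conductor of $\chi$ above $c$.
Let $\fp$ be a prime above $c$.
The closure of $x+M_1$ in the completion at $\fp$ is a fractional ideal if $\chi$ is unramified at $\fp$,
and is a coset of $1+\fp^j$ if $\chi$ has conductor exponent $j\geq1$ at $\fp$.
In both cases the local factor is non-zero.
For $p\nmid c$, the closure is a multiple of $\cO_p$, and Lemma \ref{local} applies.
Thus Lemma \ref{independence} gives
\begin{equation}\label{nonzero}
P(\chi,\phi(x)+M_2)=P(\chi,x+M_1)\neq0.
\end{equation}
For $p\nmid c$, the group $\cO(M_2)_p^\times$ preserves the closure of $\phi(x)+M_2$, and so $\chi$ is trivial on it.
By the claim, we get $\cO(M_2)_p^\times\subset\cO_p^\times$, and equality holds by symmetry.
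For odd $p$, an order in $K_p$ is determined by its unit group.
At $p=2$ the two orders agree by the hypothesis and Lemma \ref{conductor}.
Therefore $\cO(M_2)=\cO$.

It follows that $\hat M_2=t\hat M_1$ for some $t\in\mathbb{A}_f^\times$.
Modifying $t$ by an element of $\prod_{p\mid c}\Z_p^\times$, we may assume that $t$ induces $\phi$.
Now Eq.(\ref{nonzero}) shows $\chi(t)=1$ for all $\chi\in\cX$.
The non-empty set $\cX$ is stable under multiplication by the characters of
$\Pic(\cO)=\mathbb{A}_f^\times/K^\times\hat\cO^\times$.
Hence $t\in K^\times\hat\cO^\times$, which is the assertion.
\end{proof}

For $n\neq1,2,4,8$, we apply this with the following ideal.
If $n$ is not a power of 2, let $c$ be its odd part, and let $\fn=(\varpi,c)$.
If $n\geq16$ is a power of 2, let $c=n/4$ and $\fn=(\varpi/2)$.
In both cases $\cO_K/\fn\cong\Z_c$ and $c\geq3$.
Note that $2$ splits in $K$ whenever $8\mid n$, because then $(n^2+4)/4\equiv1\pmod 8$.

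\begin{lemma}\label{units}
This ideal satisfies the assumption of Proposition \ref{homothety}.
\end{lemma}

\begin{proof}
The group in question contains $-d$ but not $-1$, and so it is infinite cyclic.
Since $d$ has norm $-1$, it has a generator $-d_1$ with $d=d_1^j$, where $j\geq1$ is odd.
Let $m\geq1$ be the trace of $d_1$, which is also the norm of $d_1+1$.
Then $c\mid m\mid n$, and hence $n/m$ is a power of 2.
Suppose $j\geq3$. Since the trace of $d_1^3$ is $m^3+3m$, we have $n/m\geq m^2+3$.
If $m$ is even, then $d_1\equiv1$ modulo each prime above 2, and the norm $n/m$ of $1-d_1+\cdots+d_1^{j-1}$ is odd,
a contradiction.
If $m$ is odd, then $m^2+4\equiv5\pmod 8$, so 2 is inert and $8\nmid n$.
Then $n/m\leq4$, which forces $m=1$ and $n=4$. This case was excluded.
\end{proof}

We are ready for the first main result.

\begin{theorem}\label{lower}
If $\mathcal{S}_{\Lambda_1}$ and $\mathcal{S}_{\Lambda_2}$ are isomorphic, then $\Lambda_1$ and $\Lambda_2$ are homothetic.
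Consequently $\cN(n)\geq H(n)$ for every $n$, and for each $\varepsilon>0$ there is $c_\varepsilon>0$ with
$\cN(n)\geq c_\varepsilon n^{1-\varepsilon}$.
\end{theorem}

\begin{proof}
By Theorem \ref{Izumi} and Lemma \ref{invariant}, some isomorphism $\phi:G_{\Lambda_1}\to G_{\Lambda_2}$ matches
the two functions $\Delta$.
By Theorem \ref{construction} and Eq.(\ref{Shintani}), we have
$\log|\sigma^{-1}\Delta(k)|=-\frac12Z'(0,k+\varpi\Lambda)$ for $k\neq0$. Therefore
\begin{equation}\label{same}
Z'(0,k+\varpi\Lambda_1)=Z'(0,\phi(k)+\varpi\Lambda_2),\qquad k\in G_{\Lambda_1}.
\end{equation}
For $k=0$ both sides vanish, by the symmetry $\xi\mapsto-\xi$.
By Lemma \ref{conductor}, the two conductors have the same parity.

If $n$ is not a power of 2, we take $M_i=\varpi\Lambda_i$.
Then $M_i[\fn]$ is the odd part of $G_{\Lambda_i}$, and Proposition \ref{homothety} finishes the proof.

If $n\geq16$ is a power of 2, we put $\tilde\Lambda_i=\Lambda_i+\frac\varpi2\Lambda_i$ and $M_i=\varpi\tilde\Lambda_i$.
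These lattices have odd conductor, and $M_i[\fn]=(2\Lambda_i+\varpi\Lambda_i)/M_i$.
If the groups $G_{\Lambda_i}$ are not cyclic, then $\tilde\Lambda_i=\Lambda_i$ and $M_i[\fn]=2G_{\Lambda_i}$.
If they are cyclic, then $[\tilde\Lambda_i:\Lambda_i]=2$, and $M_i[\fn]$ is the quotient of $2G_{\Lambda_i}$
by its subgroup of order 2.
In either case $\phi$ induces an isomorphism $M_1[\fn]\to M_2[\fn]$, and Eq.(\ref{same}) gives the hypothesis of
Proposition \ref{homothety} by additivity of $Z$.
So $\tilde\Lambda_1$ and $\tilde\Lambda_2$ are homothetic.
In the cyclic case, since 2 splits, $\Lambda_i$ is the only subgroup of index 2 in $\tilde\Lambda_i$ that is not stable
under $\varpi/2$. Hence $\Lambda_1$ and $\Lambda_2$ are homothetic as well.

For $n=1,2,4,8$, the orders have discriminants $5$, $8$, $20$, $17$, $68$.
All have class number one, and for fixed $n$ the parity of the conductor determines the order.

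Finally, $d$ is the fundamental unit of $\Z[d]$.
The class number formula and Siegel's theorem give $H(n)\geq|\Pic(\Z[d])|\geq c_\varepsilon n^{1-\varepsilon}$.
\end{proof}

\section{The number of solutions for odd groups}
In this section, $G$ is an arbitrary abelian group of odd order $n\geq3$, and all implied constants are absolute.
We set $\lambda=(d-1)/\sqrt d$, which is of order $\sqrt n$.
The symbol $\E$ denotes the uniform average, and $\|v\|^2=\E|v|^2$.

\subsection{A normal form}
For odd $G$, one can take $\epsilon=\eta=1$, and $A_g=A$ is independent of $g$.
The equations become Eq.(\ref{A1})--(\ref{A3}) on $G$, and the equivalence allows us to multiply $A(h,k)$ by
an antisymmetric bicharacter \cite[Sections 5 and 6]{I18}.
By \cite[Lemma 6.2]{I18}, we have $|A(h,k)|=1/\lambda$ if $0,h,k$ are distinct, and
\begin{equation}\label{AA}
A(-x,p)A(x,q)=A(p+x,q)A(q-x,p)\qquad\text{if } x\neq0,\ x\neq q-p.
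\end{equation}

Let $b:G\to\T$ satisfy $b(0)=1$ and $b(-x)=\overline{b(x)}$.
We denote by $b_0$ the function that equals $b$ away from $0$ and has $b_0(0)=-1/\sqrt d$.
We call $b$ \emph{admissible} if some solution satisfies
$$A(h,k)=\lambda^{-1}b_0(h)b_0(k-h)b_0(-k),\qquad(h,k)\neq(0,0).$$
Solutions of this shape were used in \cite{EG11}, \cite{H26}, \cite{GSY26}.

\begin{lemma}\label{normal}
Every solution is equivalent to one given by an admissible function.
\end{lemma}

\begin{proof}
Put $C(w_0,w_1,w_2)=\lambda A(w_1-w_0,w_2-w_0)$ for distinct $w_i\in G$, and $C=1$ otherwise.
By Eq.(\ref{A1}), this is an alternating $\T$-valued cochain, and so its coboundary is trivial on quadruples with
a repetition. On the other quadruples, it is trivial by Eq.(\ref{AA}) with
$x=w_2-w_0$, $p=w_1-w_2$, $q=w_3-w_0$.
Thus $C$ is a homogeneous 2-cocycle of $G$.
After multiplication by an antisymmetric bicharacter, it is a coboundary, that is, $C(0,h,k)=b(h)b(k-h)/b(k)$.
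Taking $h=0$ and then $k=0$, we get $b(0)=1$ and $b(h)b(-h)=1$.
The entries $A(h,0)=A(0,h)=A(h,h)=-1/(d-1)$ for $h\neq0$ also agree with the required formula.
\end{proof}

We rewrite the cubic equation in a symmetric way.
Let $\cT=\{t\in G^6;\;\sum_it_i=0\}$.
For an edge $f=ij$ of the complete graph on $\{1,\dots,6\}$, we put $t_f=t_i+t_j$, and we define
$$\Pi(t)=\prod_fb(t_f),\qquad\Pi_0(t)=\prod_fb_0(t_f).$$
A \emph{cut} is the set of the nine edges joining a triple of vertices to the complementary triple.
The \emph{lines} of the cut $123|456$ are the sets $\{t+l(1,1,1,-1,-1,-1)\}_{l\in G}$ in $\cT$, and similarly for other cuts.
If $f$ belongs to the cut, then $t_f$ is constant on each line.
We call the line \emph{generic} if these nine values are non-zero.

\begin{lemma}\label{line}
If $b$ is admissible, the sum of $\Pi_0$ over any generic line is $\lambda$.
\end{lemma}

\begin{proof}
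Put $u=(-x-y,p+x,q+y)$ and $w=(0,p,q)$.
If $u_i\neq w_j$ for all $i,j$, then Eq.(\ref{A3}) reads
$$\sum_{l\in G}\prod_{i=1}^3b_0(u_i+l)b_0(-w_i-l)=\lambda\prod_{i,j=1}^3b(u_i-w_j).$$
By translation, this holds for all triples with $\sum u_i=\sum w_j$ and $u_i\neq w_j$.
We take $u_i=t_1+t_2+t_3-t_i$ and $w_j=t_1+t_2+t_3+t_{3+j}$.
Then $w_j-u_i$ are the values on the cut $123|456$, and $u_i$, $-w_j$ are the values on the other six edges.
Moving along the line adds $2l$ to all $u_i$ and $w_j$.
\end{proof}

For a set $J$ of edges, let $t_J=(t_f)_{f\in J}$.
Suppose that the graph $J$ has $k$ bipartite components, isolated vertices included.
The equations $t_J=0$ in $G^6$ leave one free parameter for each of them.
The coefficient of this parameter in $\sum t_i$ is the difference between the sizes of the two sides of the component.
If some difference is non-zero, then one of them is $1$, $2$, or $4$, and so is prime to $n$.
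Hence $t_J$ takes exactly $n^{r(J)}$ values on $\cT$, where $r(J)=6-k$ if some difference is non-zero,
and $r(J)=5-k$ otherwise.
We call $J$ independent if $r(J)=|J|$.
Inspection of the possible components gives the following facts.
\begin{itemize}
\item[(a)] A set of at most three edges is independent unless it is a perfect matching, which has $r=2$.
Any two edges lie in a common cut, and so does any perfect matching.
\item[(b)] If $r(J)=2$, then $|J|\leq3$. If $r(J)=3$, then $|J|\leq5$.
\item[(c)] If $J$ is dependent, lies in no cut, and has $r(J)\leq4$, then $r(J)=4$,
and $J$ lies in the disjoint union of a complete graph on four vertices and an edge.
\end{itemize}

\subsection{Uniform rigidity}
\begin{lemma}\label{bilinear}
Let $b$ be admissible, and let $\{f_1,f_2,f_3\}$ be a perfect matching.
Let $W=\prod_{f\neq f_1,f_2}w_f(t_f)$, where the $w_f$ are functions on $G$ and $w_{f_3}(0)=0$. Then
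$$\big|\E\,b(t_{f_1})b(t_{f_2})W\big|=O(n^{-1/2}\|W\|).$$
\end{lemma}

\begin{proof}
We may assume $f_1=12$, $f_2=56$, $f_3=34$. Consider the plane of the points
$$t+\tfrac y2(1,1,1,-1,-1,-1)+\tfrac z2(1,1,-1,1,-1,-1),\qquad y,z\in G.$$
On it, the number $k=-t_{34}$ is constant, and every edge other than $f_1,f_2$ depends on at most one of $y,z$.
So $W=W_1(y)W_2(z)$, and we may assume $k\neq0$.
The remaining factor is $b(h)b(k-h)$ with $h=t_{12}+y+z$.
As a function of $h$, it differs from $\lambda b(k)A(h,k)$ at two points only.
By Eq.(\ref{A2}), convolution with it has norm at most $\lambda+4$.
So the average over the plane is at most $\frac{\lambda+4}{n}\|W_1\|\|W_2\|$ in modulus.
We average over the planes and use the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{rigid}
There are absolute constants $c_0>0$ and $n_0$ such that for $n\geq n_0$,
any two distinct admissible functions satisfy $\|b-b'\|\geq c_0$.
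\end{prop}

\begin{proof}
Write $b'=b(1+v)$ and $\nu=\|v\|=\|b-b'\|$.
Then $v(0)=0$ and $|v|\leq2$. Since $v(-x)=\overline{v(x)}$ and $|1+v|=1$, we have $\E v=-\nu^2/2$.
We fix an edge $e$. For a non-empty set $I$ of edges, we put
$$J=I\cup\{e\},\qquad W_I=\overline{v(t_e)}\prod_{f\in I}v(t_f).$$
Conditioned on $t_g=0$, each $t_f$ is either uniform or zero, and so the Cauchy--Schwarz inequality gives
$\E(|W_I|1_{t_g=0})=O(\nu^2/n)$.
Thus in $\E(\Pi W_I)$ we may change $\Pi$ by a bounded amount on the set where some $t_g$ vanishes,
at the cost of $O(\nu^2/n)$. We use this freely.

By Lemma \ref{line}, the functions $\Pi_0$ and $\Pi_0\prod_f(1+v(t_f))$ have the same sum over each generic line of a cut
containing $e$. Multiplying by $\overline{v(t_e)}$ and averaging, we get
\begin{equation}\label{expand}
\sum_{I\neq\emptyset}\E(\Pi W_I)=O(\nu^2/n).
\end{equation}
If $|J|\leq2$ or $J$ is a perfect matching, then $J$ lies in a cut, and Lemma \ref{line} gives
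$$\E(\Pi W_I)=\frac\lambda n\E W_I+O(\nu^2/n).$$
For $I=\{e\}$, we have $\E W_I=\nu^2$.
For the other $I$ with $|J|=2$, independence and $\E v=-\nu^2/2$ give $\E W_I=O(\nu^3)$.
For a perfect matching, we have $\E|W_I|\leq2\,\E_{x,y}|v(x)v(y)v(-x-y)|\leq2\nu^3$.

In all remaining cases, $J$ contains three independent edges by (a), and so $\|W_I\|=O(\nu^3)$.
We fix two disjoint edges $f_1,f_2$ different from $e$.
The sets $I$ with $|J\setminus\{f_1,f_2\}|\geq4$ fall into groups of four with the same $I\setminus\{f_1,f_2\}$.
Summing over a group replaces $b(t_{f_1})b(t_{f_2})$ by $b'(t_{f_1})b'(t_{f_2})$.
By Lemma \ref{bilinear} for $b'$, the group contributes $O(n^{-1/2}\nu^3+\nu^2/n)$.
For the other sets we have $|J|\leq5$. Then there are two disjoint edges outside $J$,
and Lemma \ref{bilinear} for $b$ gives the same bound.

Dividing Eq.(\ref{expand}) by $\lambda/n$, we obtain $\nu^2=O(\nu^3+n^{-1/2}\nu^2)$, which proves the statement.
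\end{proof}

\subsection{Counting}
We now show that an admissible function can be read off, approximately, from a unit vector in a space of subexponential dimension.
For an integer $m\geq1$, we put
$$\xi_b=\Big(\frac1{\sqrt n}\sum_{y\in G}b(y)\delta_y\Big)^{\otimes m}\in\ell^2(G)^{\otimes m},\qquad
T(y,z)=\frac nm\sum_{i=1}^me_{y,z}^{(i)},$$
where $e^{(i)}_{y,z}$ is the matrix unit sending $\delta_z$ to $\delta_y$ in the $i$-th factor.
With $\beta(y,z)=b(-y)b(z)$, we have $\inpr{T(y,z)\xi_b}{\xi_b}=\beta(y,z)$ and
\begin{equation}\label{moment}
\inpr{T(y,z)\xi_b}{T(y',z')\xi_b}=\beta(y,z)\overline{\beta(y',z')}\Big(1-\frac1m+\frac nm\delta_{y,y'}\Big).
\end{equation}
Only the first index contributes to the large term.
To exploit this, we put $e=56$ and split the other edges into two halves:
\begin{align*}
(f_1,\dots,f_7)&=(15,25,35,45,12,13,14),\\
(g_1,\dots,g_7)&=(16,26,36,46,23,24,34).
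\end{align*}
For $x\in G\setminus\{0\}$, we define an operator on $\ell^2(G)^{\otimes7m}$, which does not depend on $b$, by
$$R_x=\frac n\lambda\,\E\Big(\bigotimes_{j=1}^7T(-t_{f_j},t_{g_j})\;\Big|\;t_e=x\Big).$$

\begin{lemma}\label{variance}
Let $D\geq1$ and $m\geq Dn^{4/7}$. For admissible $b$, the vector $\Xi_b=\xi_b^{\otimes7}$ satisfies
$$\frac1n\sum_{x\neq0}\Big(\big\|(R_x-\overline{b(x)})\Xi_b\big\|^2+\big\|(R_x^*-b(x))\Xi_b\big\|^2\Big)
=O\Big(\frac1D+\frac1n\Big).$$
\end{lemma}

\begin{proof}
Given $t_e=x\neq0$, the probability that some $t_f$ vanishes is $O(1/n)$. So Lemma \ref{line} gives
$$\inpr{R_x\Xi_b}{\Xi_b}=\frac n\lambda\overline{b(x)}\,\E(\Pi\mid t_e=x)=\overline{b(x)}+O(n^{-1/2}).$$
It remains to bound the variance $\|R_x\Xi_b\|^2-|\inpr{R_x\Xi_b}{\Xi_b}|^2$.
We expand $\|R_x\Xi_b\|^2$ by Eq.(\ref{moment}), according to the set $I\subset\{f_1,\dots,f_7\}$ of the factors
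where the Kronecker symbol is chosen.
The term $I=\emptyset$ is at most $|\inpr{R_x\Xi_b}{\Xi_b}|^2$.
For $I\neq\emptyset$, we put $J=I\cup\{e\}$ and $r=r(J)$.
The term is non-negative, and its average over $x$ is at most
$$\frac{n^2}{\lambda^2}\Big(\frac nm\Big)^{|I|}n^{1-r}\,\big\|\E(\Pi\mid t_J)\big\|^2
=O\Big(\frac1D\,n^{2-r+3|I|/7}\,\big\|\E(\Pi\mid t_J)\big\|^2\Big).$$
We check that this is $O(1/D)$.

Suppose that $J$ lies in a cut.
The average of $\Pi$ over a generic line is $O(n^{-1/2})$, and the proportion of non-generic lines is $O(1/n)$.
Hence $\|\E(\Pi\mid t_J)\|^2=O(1/n)$, and we need $3|I|/7\leq r-1$.
This holds by (b) for $r=2,3$, and by $|I|\leq7$ for $r=4$.

Otherwise $r\geq3$ by (a), and we need $3|I|/7\leq r-2$.
This is clear if $r=5$, and also if $J$ is independent, as then $|I|=r-1$.
In the situation of (c), the set $I$ lies either in the complete graph on $\{1,2,3,4\}$, or in a set
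$\{ij,kl,i5,j5,i6,j6\}$ with $\{i,j,k,l\}=\{1,2,3,4\}$.
Each half has at most four edges in such a set, and $12/7\leq2$.

Since $T(y,z)^*=T(z,y)$, the same argument with the second half applies to $R_x^*$.
\end{proof}

\begin{theorem}\label{upper}
There is an absolute constant $C$ such that $\cN(n)\leq\exp(Cn^{4/7}\log n)$ for all odd $n\geq3$.
\end{theorem}

\begin{proof}
Since each $\cN(n)$ is finite, we may assume that $n$ is large.
There are at most $n$ abelian groups of order $n$.
By Theorem \ref{Izumi} and Lemma \ref{normal}, it suffices to bound the size of a finite set $\mathcal{B}$
of admissible functions on one group $G$.

Let $m=\lceil Dn^{4/7}\rceil$.
Let $\varphi$ be the nearest point map from $\R$ onto $[-1,1]$, and let $M_1,\dots,M_{2n-2}$ be the operators
$\varphi(\operatorname{Re}R_x)$ and $\varphi(\operatorname{Im}R_x)$, $x\neq0$.
For a self-adjoint operator $R$, a unit vector $\Xi$, and $\rho\in[-1,1]$, the spectral theorem gives
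$|\inpr{\varphi(R)\Xi}{\Xi}-\rho|\leq\|(R-\rho)\Xi\|$.
So by Lemma \ref{variance}, if the constant $D$ and then $n$ are large enough, the vector
$$p_b=(\inpr{M_j\Xi_b}{\Xi_b})_j\in\R^{2n-2}$$
is within Euclidean distance $c_0\sqrt n/3$ of the list of the real and imaginary parts of $\overline{b(x)}$, $x\neq0$.
By Proposition \ref{rigid}, the vectors $p_b$ are at mutual distance at least $c_0\sqrt n/3$.

Let $\gamma_j$ be independent standard Gaussian variables.
Sudakov's minoration \cite[Theorem 3.18]{LT91} gives an absolute constant $c_1>0$ with
$$c_1\sqrt{n\log|\mathcal{B}|}\leq\E\max_{b\in\mathcal{B}}\sum_j\gamma_j(p_b)_j
\leq\E\,\lambda_{\max}\Big(\sum_j\gamma_jM_j\Big),$$
where $\lambda_{\max}$ is the largest eigenvalue.
For self-adjoint matrices of size $N$, the last expectation is at most $(2\|\sum_jM_j^2\|\log N)^{1/2}$
\cite[Theorem 4.6.1]{Tr15}.
Here $\|M_j\|\leq1$ and $N=n^{7m}$. Therefore $\log|\mathcal{B}|=O(m\log n)$.
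\end{proof}

\section{Examples}
The first values of the lower bound are as follows.
$$\begin{array}{c|ccccccccccccccc}
n&1&2&3&4&5&6&7&8&9&10&11&12&13&14&15\\ \hline
H(n)&1&1&1&2&1&2&1&2&2&2&2&4&1&3&3
\end{array}$$
For $n=4$, the orders of discriminants 20 and 5 give the $3^{\Z_4}$ subfactor and the $3^{\Z_2\times\Z_2}$ subfactor
of \cite[Section 9]{I18}.
For $n=11$, the orders of discriminants 125 and 5 give two different $3^{\Z_{11}}$ subfactors.
For $n=12$, we get three $3^{\Z_{12}}$ subfactors and one $3^{\Z_2\times\Z_6}$ subfactor.
For $n=15$, the class number of $\Q(\sqrt{229})$ is 3, in agreement with the three categories for $\Z_{15}$ found in \cite{GSY26}.

\begin{cor}
If $n\notin\{1,2,3,5,7,13,17\}$, there are at least two $3^n$ subfactors.
\end{cor}

\begin{proof}
If $H(n)=1$, then $\Z[d]=\cO_K$ has class number one. In particular $4\nmid n$.
For odd $n$, the number $n^2+4$ is then square-free, and Bir\'o's theorem \cite{B03} gives $n\in\{1,3,5,7,13,17\}$.
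If $n\equiv2\pmod 4$ and $n>2$, the discriminant $n^2+4$ has at least two prime factors.
As $d$ has norm $-1$, the class number is then even by genus theory.
\end{proof}

\begin{remark}
The equality $\cN(n)=H(n)$ amounts to the statement that every $3^n$ subfactor is one of the $\mathcal{S}_\Lambda$.
Theorem \ref{lower} is the injective half of this conjectural classification.
The surjective half remains open, and Theorem \ref{upper} only limits the number of possible exceptions for odd $n$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AH99} M. Asaeda and U. Haagerup,
\textit{Exotic subfactors of finite depth with Jones indices $(5+\sqrt{13})/2$ and $(5+\sqrt{17})/2$},
Comm. Math. Phys. \textbf{202} (1999), 1--63.

\bibitem{B03} A. Bir\'o, \textit{Yokoi's conjecture}, Acta Arith. \textbf{106} (2003), 85--104.

\bibitem{BG20} J. Bri\"et and S. Gopi,
\textit{Gaussian width bounds with applications to arithmetic progressions in random settings},
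Int. Math. Res. Not. (2020), 8673--8696.

\bibitem{C26} H. Chapdelaine, \textit{Single-shift rigidity for finite quantum dilogarithms}, arXiv:2612.46650.

\bibitem{ENO05} P. Etingof, D. Nikshych, and V. Ostrik, \textit{On fusion categories},
Ann. of Math. \textbf{162} (2005), 581--642.

\bibitem{EG11} D. E. Evans and T. Gannon,
\textit{The exoticness and realisability of twisted Haagerup--Izumi modular data},
Comm. Math. Phys. \textbf{307} (2011), 463--512.

\bibitem{GSY26} T. Gannon, A. Schopieray, and H. Yadav, \textit{On Haagerup--Izumi fusion categories}, arXiv:2609.25185.

\bibitem{GRW26} S. Garoufalidis, D. Radchenko, and C. Wheeler,
\textit{Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles}, arXiv:2611.12257.

\bibitem{H26} T.-C. Huang, \textit{Cyclic Haagerup--Izumi fusion categories at every odd order}, arXiv:2609.15986.

\bibitem{I01} M. Izumi, \textit{The structure of sectors associated with Longo--Rehren inclusions. II. Examples},
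Rev. Math. Phys. \textbf{13} (2001), 603--674.

\bibitem{I17} M. Izumi, \textit{A Cuntz algebra approach to the classification of near-group categories},
Proc. Centre Math. Appl. Austral. Nat. Univ. \textbf{46} (2017), 222--343.

\bibitem{I18} M. Izumi, \textit{The classification of $3^n$ subfactors and related fusion categories},
Quantum Topol. \textbf{9} (2018), 473--562; arXiv:1609.07604.

\bibitem{KW04} I. Kerenidis and R. de Wolf,
\textit{Exponential lower bound for 2-query locally decodable codes via a quantum argument},
J. Comput. System Sci. \textbf{69} (2004), 395--420.

\bibitem{K24} G. S. Kopp,
\textit{The Shintani--Faddeev modular cocycle: Stark units from $q$-Pochhammer ratios}, arXiv:2411.06763.

\bibitem{LT91} M. Ledoux and M. Talagrand, \textit{Probability in Banach spaces}, Springer, 1991.

\bibitem{RW26} D. Radchenko and C. Wheeler, \textit{Real quadratic fields and finite quantum dilogarithms I}, arXiv:2609.21892.

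\bibitem{RWS} D. Radchenko and C. Wheeler, preprint on the rank one Stark conjectures for real quadratic fields, 2026,
as quoted in \cite[Section 1.2]{GRW26}.

\bibitem{T84} J. Tate, \textit{Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$}, Birkh\"auser, 1984.

\bibitem{Tr15} J. A. Tropp, \textit{An introduction to matrix concentration inequalities},
Found. Trends Mach. Learn. \textbf{8} (2015), 1--230.
\end{thebibliography}

\end{document}
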